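\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[all]{xy}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\MZ}{\mathbf{M}\Z}
\newcommand{\MB}{\mathbf{M}\underline{\Z}}
\newcommand{\HB}{H\underline{\Z}}
\newcommand{\Et}{\widetilde{E}}
\newcommand{\git}{/\!\!/}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\wkeq}{\simeq}
\newcommand{\iso}{\cong}
\DeclareMathOperator*{\colim}{colim}
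\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\iHom}{\underline{Hom}}
\DeclareMathOperator{\RRe}{Re}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\begin{document}
\title[Bredon motivic cohomology and quotients]{Bredon motivic cohomology for algebraic groups and motives of quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Bredon motivic cohomology for every linear algebraic group $G$ over a field of characteristic zero, as a zero slice of the equivariant sphere spectrum.
For reductive $G$ we prove that it extends the motivic cohomology of the quotients $X\git G$ to a theory graded by representations, and we deduce an integral splitting principle for the motives of these quotients.
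The spectrum agrees with the one built from equivariant correspondences when $G$ is finite, and it satisfies a Beilinson-Lichtenbaum theorem with respect to the Bredon cohomology of compact Lie groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The simplest cohomology theory for spaces with an action of a compact Lie group $K$ is the singular cohomology of the orbit space. A theorem of Lewis-May-McClure \cite{LMM} extends it to a theory graded by the representations of $K$, namely Bredon cohomology with coefficients in the constant Mackey functor $\underline{\Z}$. This extension is the ordinary cohomology of stable equivariant homotopy theory, and it is the source of transfer maps between orbit spaces. Its first application was a short proof of Oliver's theorem \cite{Oli}, the Conner conjecture.

In this article we prove the algebro-geometric form of that theorem over a field $k$ of characteristic zero. The compact Lie group is replaced by a reductive group $G$, the orbit space by the quotient $X\git G$ of geometric invariant theory, and singular cohomology by integral motivic cohomology.

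The equivariant higher Chow groups of Edidin-Graham \cite{EG} are defined for all linear algebraic groups, but they form a Borel style theory and in general do not compute the cohomology of $X\git G$. A Bredon style theory was introduced for finite groups by Heller-Voineagu-{\O}stv{\ae}r \cite{HVO}, using equivariant finite correspondences. For $G=\Z/2$ they studied its representing spectrum and compared it with topological Bredon cohomology \cite{HVO2}. Finite correspondences are poorly suited to groups of positive dimension. A connected group fixes every point in the support of an invariant zero-cycle, so such cycles on a representation $V$ see only $V^G$. By contrast, the Bredon homology of the standard representation sphere of the circle has a class in degree two.

We therefore take as our model Voevodsky's theorem that the motivic cohomology spectrum $\MZ$ is the zero slice of the sphere \cite{V:zero}. In Hoyois's category of motivic $G$-spectra \cite{Hoy}, call a spectrum effective if it is built from suspension spectra of smooth $G$-varieties. We define $\MB_G$ by localizing the sphere, among effective spectra, so as to kill the Thom spaces of all equivariant vector bundles of positive rank. (In topology the zero slice of the sphere for a finite group is $\HB$, by Hill-Hopkins-Ravenel \cite{HHR}.) This gives a commutative ring spectrum, a category $\DM_G(k)$ of modules over it, and groups $H^p_G(X,\Z(V))$ for all representations $V$. It is the unique effective $G$-spectrum whose cohomology in weight zero is the constant sheaf $\Z$, see Theorem \ref{thm:char}. The definition says nothing directly about the other weights. Our main result determines the theory in all integer weights.

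\begin{theorem}[Quotient Theorem]\label{thm:A}
Let $G$ be a linear algebraic group over $k$. The inflation functor $\DM(k)\to\DM_G(k)$ is fully faithful and has a left adjoint. If $G$ is reductive and $X$ is a smooth $G$-variety with a good quotient $X\git G$, then this left adjoint sends the motive of $X$ to $M(X\git G)$. In particular, for all $p$ and $q$,
$$
H^p_G(X,\Z(1^q))\iso H^{p}_{\mathcal M}(X\git G,\Z(q)).
$$
\end{theorem}

The theorem applies to every smooth affine $G$-variety and to the semistable locus in a smooth projective one. There is no condition on stabilizers and no prime is inverted. The quotient is usually singular, and its motivic cohomology is taken in the cdh topology.

Theorem \ref{thm:A} is proved as Theorems \ref{thm:quot} and \ref{thm:adj}. The central step is Theorem \ref{thm:eff}, which says that the genuine fixed points of an effective $G$-spectrum are effective. For finite groups this follows from the tom Dieck splitting of Gepner-Heller \cite{GH}. We prove it in general by means of a finite cell decomposition, Proposition \ref{prop:cells}, in which orbits are replaced by gerbes with reductive stabilizers. Effectivity gives the Quotient Theorem for gerbes over fields, and Luna's fundamental lemma together with a contraction argument reduces the general case to that one. The last reduction is a motivic form of a method that Kinjo \cite{Kin} applies to constructible sheaves. Characteristic zero is needed for resolution of singularities, for Levi subgroups, and for the linear reductivity of $\GL_n$. We do not treat singular $X$.

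We draw three consequences. The first is a motivic Oliver transfer, whose statement involves no equivariant theory.

\begin{theorem}\label{thm:B}
Let $H\subseteq G$ be reductive groups and $X$ a smooth $G$-variety with a good quotient. There is a map $M(X\git G)\to M(X\git H)$ whose composite with the projection to $M(X\git G)$ is multiplication by the Euler characteristic $\chi(G/H)$. In particular, if $N$ is the normalizer of a maximal torus of $G$, then $M(X\git G)$ is a direct summand of $M(X\git N)$ in Voevodsky's category with integral coefficients.
\end{theorem}

The second identifies the spectrum of Heller-Voineagu-{\O}stv{\ae}r as a zero slice for every finite group. A result of this kind for $G=\Z/2$, due to Heller and {\O}stv{\ae}r, is announced in the introduction of \cite{HVO2}.

\begin{theorem}\label{thm:C}
Let $G$ be a finite group with regular representation $\rho$. Then $\MB_G$ is equivalent to the motivic $G$-spectrum with spaces $\Z_{tr,G}(T^{n\rho})$, and $\DM_G(k)$ is equivalent to the stable category of motives built from equivariant finite correspondences.
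\end{theorem}

The third shows that we have found the right theory for groups of positive dimension.

\begin{theorem}\label{thm:D}
Let $G$ be a complex reductive group with maximal compact subgroup $K$. The Betti realization of $\MB_G$ is the genuine $K$-spectrum $\HB$. For every smooth $G$-variety $X$, representation $V$ of dimension $|V|$, and integer $\ell\geq 1$, the map
$$
H^p_G(X,\Z/\ell(V))\to H_K^{V+p-2|V|}(X(\C),\underline{\Z/\ell})
$$
is bijective for $p\leq |V|$ and injective for $p=|V|+1$.
\end{theorem}

Some related work should be mentioned. Khan-Ravi \cite{KR} define a genuine motivic cohomology spectrum for a large class of stacks by a different method, and we do not compare it with ours. Isotropy separation and geometric fixed points, which we use for reductive gerbes, are developed for finite stabilizers in \cite{GH} and by Bachmann \cite{Bac}. Transfers along fiber bundles with fiber $G/N$, and the resulting splitting principle for Borel style theories, are due to Levine \cite{Lev:euler} and Joshua-Pelaez \cite{JP}. The map $X\git N\to X\git G$ is in general neither a fiber bundle nor proper.

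The paper is arranged in the following way. Section \ref{sec:stacks} collects facts about quotient stacks and gerbes. Section \ref{sec:cells} contains the cell decomposition and Section \ref{sec:eff} the effectivity theorem. Bredon motivic cohomology is defined in Section \ref{sec:bred}. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:quot}, Theorem \ref{thm:C} in Section \ref{sec:cycles}, and Theorem \ref{thm:D} in Section \ref{sec:top}.

\textbf{Notation and conventions.} The field $k$ has characteristic zero and $F$ denotes a finitely generated extension of $k$. Varieties are quasi-projective, and a $G$-variety is one with an equivariant immersion into the projective space of a representation. Reductive groups need not be connected. A good quotient of $X$ is an invariant affine morphism to a variety $X\git G$ whose structure sheaf is the sheaf of invariant functions.

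We work with $\infty$-categories and write $\Map$ for mapping spectra. We identify $\DM(k)$ with the category of $\MZ$-modules \cite{RO}. For a variety $a:Q\to\spec(k)$ we put $\MZ_Q=a^*\MZ$ and $h(Q)=a_*\MZ_Q\in\DM(k)$. Then $h(Q)$ is the dual of the geometric motive $M(Q)$ and computes the cdh motivic cohomology of $Q$ \cite{CD}.

\section{Quotient stacks and gerbes}\label{sec:stacks}

This section fixes the formalism that we use and records some facts about gerbes.

\subsection{Motivic spectra}
By a \textit{stack} over $F$ we mean one of the form $[X/\GL_n]$ for a $\GL_n$-variety $X$. This class contains $[X/G]$ for any linear algebraic group $G$ and $G$-variety $X$. Write $\Sm_{\cX}$ for the category of smooth quasi-projective morphisms $\cY\to\cX$. Hoyois constructs a stable presentably symmetric monoidal category $\SH(\cX)$, which for $\cX=BG$ is the category of motivic $G$-spectra. We write $\cY_+$ for the suspension spectrum of $\cY\in\Sm_\cX$ and $E_\cY$ for the pullback of $E$ to $\cY$. Properties (1)--(4) below are from \cite[Theorems 1.1 and 1.3--1.5, and \S6]{Hoy}, see \cite{Hoy2} for the formulation in terms of stacks.

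\begin{enumerate}
\item The category $\SH(\cX)$ is obtained universally from pointed presheaves on $\Sm_\cX$ by imposing Nisnevich excision, contracting torsors under vector bundles, and inverting the Thom spaces $T^V$ of vector bundles $V$ on $\cX$. We write $E\tw{V}=E\otimes T^V$, and $E\tw{m}$ if $V$ is trivial of rank $m$. The twist $\tw{\xi}$ is defined up to equivalence for any $\xi\in K_0(\cX)$. The objects $\cY_+\tw{-V}$ are compact generators.

\item Any morphism $f$ of stacks gives an adjunction $f^*\dashv f_*$, and $f_*$ preserves colimits. If $p$ is smooth and quasi-projective then $p^*$ has a left adjoint $p_\#$, which satisfies the projection formula and commutes with all pullbacks. Hence $p^*$ commutes with all direct images. If $p$ is a torsor under a vector bundle then $p^*$ is fully faithful.

\item The gluing theorem holds for closed immersions. If $\cY'\subseteq\cY$ is a closed immersion in $\Sm_\cX$ with normal bundle $\nu$ and complement $\cU$, then $\cY/\cU$ is the Thom space of $\nu$. Writing $p',p,u$ for the three structure maps, we get \textit{Gysin sequences}
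$$
u_\#\one\tw{\xi}\to p_\#\one\tw{\xi}\to p'_\#\one\tw{\xi+\nu},\qquad
p'_*\one\tw{\xi-\nu}\to p_*\one\tw{\xi}\to u_*\one\tw{\xi}.
$$

\item If $p$ is smooth and projective with tangent bundle $T_p$, then $p_\#\wkeq p_*\tw{T_p}$ and $p_\#\one\tw{\xi}$ is dualizable.
\end{enumerate}

Every $\cY\in\Sm_\cX$ carries a vector bundle torsor which is affine over $\cX$ \cite[Proposition 2.20]{Hoy}. We also use \textit{continuity}. Suppose that $\cX$ maps to an integral variety with generic point $\eta$. Smooth stacks, Nisnevich squares, vector bundles and torsors over $\cX_\eta$ spread out to the restrictions $\cX_U$ over dense opens $U$. Consequently the generators of $\SH(\cX_\eta)$ come from the $\cX_U$, and maps from them to a spectrum pulled back from $\cX$ are computed as colimits over $U$. In particular direct images commute with passage to the generic fiber.

A spectrum is \textit{effective} if it lies in the localizing subcategory $\SH(\cX)^{\eff}$ generated by the $\cY_+$. Thom spaces of vector bundles are effective.

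\subsection{Gerbes}
By a \textit{gerbe} $\pi:\cZ\to B$ we mean a stack which is an fppf gerbe over a smooth variety $B$. The morphism $\pi$ is smooth. Every reduced stack has a dense open substack which is a gerbe \cite[Tag 06RC]{Stacks}. Hence every stack has a finite stratification by gerbes, and a reduced stack with one point is a gerbe over a field. If $\cG$ is a gerbe over $F$, then a stack which is quasi-projective over $\cG$ and smooth over $F$ is smooth over $\cG$, as one sees on a smooth cover $\spec(F')\to\cG$. So the Gysin sequences in $\SH(\cG)$ apply to any stratification by smooth substacks.

Stabilizers are always taken at geometric points. The \textit{size} of an algebraic group $H$ is the pair $(\dim H,|\pi_0H|)$, ordered lexicographically. A proper closed subgroup has smaller size, and only finitely many sizes occur among the stabilizers of a stack.

Say that a gerbe $\pi:\cZ\to B$ is \textit{reductive} if $B$ is affine and $\cZ=[Z/\GL_n]$ with $Z$ affine. Then $B=Z\git\GL_n$. Over a field this means that the stabilizer is reductive, by Matsushima's criterion. Quasi-coherent sheaves on a reductive gerbe have no higher cohomology. Every vector bundle on it splits as $N=\pi^*\pi_*N\oplus N'$, where $N'$ is \textit{moving}, meaning that no nonzero vector of $N'$ is fixed by the whole stabilizer. The same splitting exists on any gerbe with finite stabilizers.

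\begin{lemma}\label{lem:levi}
Let $\cZ\to B$ be a gerbe. After replacing $B$ by a dense open, there is a reductive gerbe $\cL\to B$ and a $B$-morphism $\cL\to\cZ$ which is a composite of vector bundle torsors.
\end{lemma}
\begin{proof}
By spreading out we may assume that $B$ is the spectrum of a field. Let $U_0\supseteq U_1\supseteq\cdots\supseteq U_r=1$ be the derived series of the unipotent radical of the inertia group, and let $\cZ_i$ be the rigidification of $\cZ$ along $U_i$ \cite[Theorem A.1]{AOV}. Then $\cL=\cZ_0$ has reductive stabilizer, and $\cZ_{i+1}\to\cZ_i$ is a gerbe banded by the vector bundle $W_i=U_i/U_{i+1}$.

Starting with the identity, we construct sections $s_i:\cL\to\cZ_i$. Since $H^2(\cL,s_i^*W_i)=0$, the gerbe $\cL\times_{\cZ_i}\cZ_{i+1}\to\cL$ has a section, and such a section is a torsor under the pullback of $W_i$. Let $s_{i+1}$ be its composite with the projection to $\cZ_{i+1}$, which is a base change of $s_i$. Then $s_r$ is the required map.
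\end{proof}

\section{Cell decompositions}\label{sec:cells}

In this section $\cG$ is a gerbe over $F$, for example $BG$. We show that the compact objects of $\SH(\cG)$ are built from reductive gerbes, and we keep track of the Tate twists which occur.

\begin{lemma}\label{lem:cpt}
Let $p:\cY\to\cG$ be in $\Sm_\cG$ and let $N$ be a vector bundle on $\cY$. Then $p_\#\one\tw{N}$ and $p_*\one\tw{T_p+N}$ lie in the thick subcategory generated by the objects
$$
q_\#\one\tw{N'}\wkeq q_*\one\tw{T_q+N'},
$$
where $q$ is smooth and projective and $N'$ is a vector bundle. In particular both are effective and dualizable.
\end{lemma}
\begin{proof}
Embed $\cY$ as a dense open of a reduced stack projective over $\cG$, and extend $N$ to a coherent sheaf. After blowing up a Fitting ideal and dividing by torsion, the extension is locally free. Resolution of singularities is functorial for smooth morphisms \cite[Theorem 3.36]{Kol} and so applies to stacks. We obtain a smooth projective compactification $\overline{\cY}$ over which $N$ extends.

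Stratify the boundary by smooth substacks $p_i:\cY_i\to\cG$ with normal bundles $\nu_i$. By the Gysin sequences, our two objects differ from those attached to $\overline{\cY}$ by extensions of shifts of the $p_{i\#}\one\tw{N+\nu_i}$ and of the $p_{i*}\one\tw{T_{p_i}+N}$ respectively. The lemma follows by induction on the relative dimension.
\end{proof}

\begin{definition}
A \textit{cell} of weight $m$ is an object $q_*\one\tw{m}$ of $\SH(\cG)$, where $q:\cZ\to\cG$ is in $\Sm_\cG$, the stack $\cZ$ is a reductive gerbe over a connected variety $B$ with trivial tangent bundle, and $m\geq\dim B$.
\end{definition}

Note that $q_*\one$ is the dual of $\cZ_+$. The inequality $m\geq\dim B$ is the source of the effectivity in the next section.

\begin{proposition}\label{prop:cells}
Let $p:\cY\to\cG$ be in $\Sm_\cG$ and let $N$ be a vector bundle on $\cY$. Then $p_*\one\tw{T_p+N}$ is a finite iterated extension of cells $q_*\one\tw{m}$ such that $q$ factors through $p$ and $m$ is at most the rank of $T_p+N$.
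\end{proposition}
\begin{proof}
Write $\cY=[Y/\GL_n]$ and let $T_\cY=T_Y-\mathfrak{gl}_n\in K_0(\cY)$ be the class of the tangent complex. Let $\mathfrak i_\cY$ be the Lie algebra of the inertia group, that is, the kernel of $\mathfrak{gl}_n\times Y\to T_Y$. Its fibers may vary in dimension. Call $\xi\in K_0(\cY)$ \textit{positive} if $\xi=T_\cY+\mathfrak a$ for a vector bundle $\mathfrak a$ which receives a fiberwise injective linear map from $\mathfrak i_\cY$. We make three observations.

\begin{enumerate}
\item[(a)] If $\cY\to B$ is a gerbe then $\mathfrak i_\cY$ is a vector bundle and $T_\cY=T_B-\mathfrak i_\cY$. So the positive classes are exactly the classes $T_B+N$ with $N$ a vector bundle.
\item[(b)] If $\xi$ is positive and $g:\cY'\to\cY$ is smooth and representable, then $\xi+T_g$ is positive on $\cY'$, since $\mathfrak i_{\cY'}$ injects into $g^*\mathfrak i_\cY$.
\item[(c)] If $\xi$ is positive and $\cY'\subseteq\cY$ is a smooth substack with normal bundle $\nu$, then $\xi-\nu$ is positive on $\cY'$.
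\end{enumerate}

By (a) and (b) the class $T_p+N$ is positive. We prove the assertion for $p_*\one\tw{\xi}$ and every positive $\xi$, by induction on the largest size of a stabilizer of $\cY$ and then on $\dim\cY$.

By (c) and the Gysin sequence we may replace $\cY$ by any dense open substack. So we may assume that $\cY$ is a gerbe over a connected variety $B$ with trivial tangent bundle, that $\xi=T_B+N$, and that there is a map $\cL\to\cY$ as in Lemma \ref{lem:levi}. Shrinking $B$ once more, we may write $N|_\cL=\mathcal O^r\oplus N'$ with $N'$ moving. Let $q$ and $u$ be the structure maps of $\cL$ and of $N'-0$. Homotopy invariance gives $p_*\one\tw{\xi}\wkeq q_*\one\tw{\xi}$, and the Gysin sequence of the zero section of $N'$ reads
$$
q_*\one\tw{\dim B+r}\to q_*\one\tw{\xi}\to u_*\one\tw{\xi}.
$$
The first term is a cell. On $N'-0$ the class $\xi=(T_B+\mathcal O^r)+N'$ is positive by (a) and (b). Since $N'$ is moving, the stabilizers of $N'-0$ are proper subgroups of those of $\cL$. The induction hypothesis therefore applies to the last term. No step has increased the rank of $\xi$.
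\end{proof}

\begin{corollary}\label{cor:gen}
\begin{enumerate}
\item Every effective object of $\SH(\cG)$ lies in the localizing subcategory generated by the cells.
\item Every compact object of $\SH(\cG)$ is dualizable. The compact objects form the thick subcategory generated by the $q_*\one\tw{m}$, where $m\in\Z$ and $q:\cZ\to\cG$ runs over the reductive gerbes in $\Sm_\cG$. The same holds for the duals $\cZ_+\tw{m}$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma \ref{lem:cpt} and Proposition \ref{prop:cells}, each $\cY_+$ is dualizable and lies in the thick subcategory generated by cells. This gives (1) and the dualizability.

Let $\mathcal C$ be the thick subcategory generated by all $\cY_+\tw{m}$ with $m\in\Z$. It is closed under tensor products. For a vector bundle $V$ on $\cG$, the object $\one\tw{V}$ is an extension of cells, so its dual $\one\tw{-V}$ lies in $\mathcal C$. Hence $\mathcal C$ consists of all compact objects, and these are generated by twists of cells. The last claim follows by duality.
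\end{proof}

\section{Effectivity of fixed points}\label{sec:eff}

For a gerbe $f:\cG\to\spec(F)$ we now show that $f_*$ preserves effective spectra. When $\cG=BG$ this functor takes genuine fixed points. Gerbes without a section cannot be avoided, since they occur in the induction.

\subsection{Geometric fixed points}
Suppose that $\cG$ is reductive, with stabilizer $H$. For $\cY\in\Sm_\cG$, let $\Phi\cY$ be the functor $U\mapsto\mathrm{Hom}_\cG(\cG\times U,\cY)$ on $F$-schemes. Over a finite extension of $F$ we have $\cG=BH$ and $\cY=[Y/H]$, and there $\Phi\cY=Y^H$. Since $H$ is linearly reductive, descent shows that $\Phi\cY$ is a smooth variety and that $\cG\times\Phi\cY\to\cY$ is a closed immersion with moving normal bundle. We say that $\cY$ has \textit{no fixed points} if $\Phi\cY$ is empty.

There are countably many simple vector bundles on $\cG$. So we may choose moving bundles $V_1\subseteq V_2\subseteq\cdots$ such that, for each $n$, every moving bundle embeds in some $V_{n'}/V_n$. Put $\Et=\colim_n\one\tw{V_n}$, the maps being given by zero sections.

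\begin{lemma}\label{lem:phi}
\begin{enumerate}
\item If $\cY$ has no fixed points then $\Et\otimes\cY_+\wkeq 0$. In particular $\one\to\Et$ is an idempotent algebra.
\item The functor $A\mapsto\Et\otimes f^*A$ is an equivalence from $\SH(F)$ to the category of $\Et$-modules, with inverse $f_*$. In particular $f_*\Et\wkeq\one$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we may pass to a vector bundle torsor and assume that $\cY$ is affine over $\cG$. Embed it in a vector bundle on $\cG$, and let $V$ be the moving part of that bundle. The projection $\cY\to V$ misses the zero section, because $\cY$ has no fixed points. Hence $\cY_+\to\cY_+\tw{V}$ is null. So the system $\cY_+\tw{V_n}$ has a cofinal subsequence with null transition maps. The fiber of $\one\to\Et$ is $\colim_n(V_n-0)_+$, which is therefore killed by $\Et$. This is idempotence.

For (2), observe that $\Phi:\Sm_\cG\to\Sm_F$ preserves finite products and Nisnevich squares. By linear reductivity it preserves vector bundle torsors. It sends the Thom space of $V$ to that of $f_*V$. Thus it extends to a symmetric monoidal, colimit preserving functor $\Phi:\SH(\cG)\to\SH(F)$, with $\Phi f^*\wkeq\id$ and $\Phi\Et\wkeq\one$.

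Let $\cY'=\cG\times\Phi\cY$ have normal bundle $\nu$ in $\cY$. Neither $\cY-\cY'$ nor $\nu-0$ has fixed points. By (1), the maps from $\cY_+$ and from $\cY'_+$ to
$$
\cY/(\cY-\cY')\wkeq\nu/(\nu-0)
$$
become equivalences after tensoring with $\Et$. Hence so does $\cY'_+\to\cY_+$. These inclusions are natural and compatible with products, so the universal property of $\SH(\cG)$ yields an equivalence $\Et\otimes f^*\Phi(-)\wkeq\Et\otimes(-)$. Thus $\Phi$ is inverse to $\Et\otimes f^*$ on $\Et$-modules. It then agrees there with the right adjoint $f_*$.
\end{proof}

\subsection{Proof of effectivity}

\begin{lemma}\label{lem:field}
Let $e:\spec(F')\to\spec(F)$ be given by a finitely generated extension of transcendence degree $d$. If $A\in\SH(F')$ is effective, so is $e_*A\tw{d}$.
\end{lemma}
\begin{proof}
The functor $e_*$ preserves colimits. By Lemma \ref{lem:cpt} we may assume that $A=y_*\one\tw{T_y+N}$, where $y:Y\to\spec(F')$ is smooth. Spread out $Y$ and $N$ over a smooth $F$-variety with function field $F'$ and trivial tangent bundle. By continuity $e_*A\tw{d}$ is a filtered colimit of objects $w_*\one\tw{T_w+N}$, where $w:Y_U\to\spec(F)$ is smooth. These are effective by Lemma \ref{lem:cpt}.
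\end{proof}

\begin{theorem}\label{thm:eff}
For every gerbe $f:\cG\to\spec(F)$, the functor $f_*$ sends $\SH(\cG)^{\eff}$ to $\SH(F)^{\eff}$.
\end{theorem}
\begin{proof}
Call a gerbe over a field \textit{good} if the direct image of $\one$ to that field is effective. Let $C=q_*\one\tw{m}$ be a cell with underlying gerbe $\pi:\cZ\to B$. We claim that $f_*C$ is effective provided that the fibers of $\pi$ over all points of $B$ are good.

Put $r=m-\dim B\geq 0$. For a smooth subvariety $B'\subseteq B$, let $\Gamma(B')\in\SH(F)$ be the direct image of $\one\tw{T_{B'}+r}$ from $\cZ\times_BB'$. Then $\Gamma(B)=f_*C$. We show that every $\Gamma(B')$ is effective, by induction on $d=\dim B'$. We may assume that $B'$ is connected, with generic point $\eta$. If $U\subseteq B'$ is a dense open, the Gysin sequences exhibit the fiber of $\Gamma(B')\to\Gamma(U)$ as an extension of objects $\Gamma(B'')$ with $\dim B''<d$. So it suffices to see that
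$$
\colim_U\Gamma(U)\wkeq e_*\pi_{\eta*}\one\tw{d+r}
$$
is effective, where $e:\eta\to\spec(F)$. This follows from Lemma \ref{lem:field} because $\cZ_\eta$ is good. The claim is proved.

Next we show that every reductive gerbe $\cG$ over a field is good. We use induction on the size of the stabilizer, for all fields $F$ at once. If $u_n:V_n-0\to\cG$ is the projection, the Gysin sequence gives
$$
\one\to\one\tw{V_n}\to u_{n*}\one\tw{T_{u_n}}.
$$
By Proposition \ref{prop:cells} the last term is an extension of cells which map to $V_n-0$. Their stabilizers are reductive and have smaller size, so by the claim their direct images are effective. Passing to the colimit, the cofiber of $f_*\one\to f_*\Et$ is effective. Since $f_*\Et\wkeq\one$ by Lemma \ref{lem:phi}, the gerbe $\cG$ is good.

The claim now applies to every cell over an arbitrary gerbe $\cG$, and Corollary \ref{cor:gen}(1) finishes the proof.
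\end{proof}

\section{Bredon motivic cohomology}\label{sec:bred}

We now define the spectrum $\MB$, characterize it, and compute its direct image along a gerbe over a field.

\subsection{Definition and first properties}
Let $\SH(\cX)^{>0}$ be the localizing subcategory generated by the objects $p_\#\one\tw{N}$, where $p:\cY\to\cX$ is in $\Sm_\cX$ and $N$ is a vector bundle on $\cY$ of positive rank. It is a tensor ideal of $\SH(\cX)^{\eff}$. Every effective $E$ sits in a unique cofiber sequence $E^{>0}\to E\to s_0E$, with $E^{>0}\in\SH(\cX)^{>0}$ and $s_0E$ right orthogonal to this subcategory. The localization $s_0$ is compatible with tensor products.

\begin{definition}
For a smooth stack $\cX$, let $\MB_\cX$ be the commutative ring spectrum $s_0(\one)$. Write $\MB_G=\MB_{BG}$, and $\DM_G(k)$ for its category of modules. The \textit{Bredon motivic cohomology} of a smooth $G$-variety $X$ with weight a virtual representation $V$ is
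$$
H^p_G(X,\Z(V))=\pi_{2|V|-p}\Map(X_+,\MB_G\tw{V}).
$$
The groups $H^p_G(X,\Z/\ell(V))$ are defined in the same way from $\MB_G/\ell$.
\end{definition}

The indexing is that of \cite[\S5]{HVO}.

\begin{proposition}\label{prop:basic}
\begin{enumerate}
\item If $\cX$ is a smooth stack and $p:\cY\to\cX$ is in $\Sm_\cX$, then $p^*\MB_\cX\wkeq\MB_\cY$. The same holds for passage to a generic fiber. In particular $\MB_G$ restricts to $\MB_H$ for every closed subgroup $H$.
\item For a smooth variety $Y$ we have $\MB_Y\wkeq\MZ_Y$.
\item There is a ring map $\MZ_\cX\to\MB_\cX$ from the pullback of $\MZ$, compatible with (1).
\end{enumerate}
\end{proposition}
\begin{proof}
All pullbacks preserve $\SH^{\eff}$ and $\SH^{>0}$. So does $p_\#$, and hence $p^*$ preserves the right orthogonal of $\SH^{>0}$. By continuity this also holds for generic fibers. This proves (1).

Over $k$ the subcategory $\SH^{>0}$ is $\SH^{\eff}\tw{1}$, because vector bundles on varieties are locally trivial. So $s_0(\one)\wkeq\MZ$ over $k$ by Voevodsky's theorem \cite{V:zero}, and (2) follows from (1). For (3), the map $\one\to\MZ_\cX$ has fiber in $\SH(\cX)^{>0}$, so that $s_0(\MZ_\cX)\wkeq\MB_\cX$.
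\end{proof}

If $U$ is an open subset of a representation such that $X\times U$ is a $G$-torsor over a variety, then (1) and (2) give a map from $H^p_G(X,\Z(1^q))$ to the motivic cohomology of $(X\times U)/G$. This is the comparison with the equivariant higher Chow groups of \cite{EG}.

\begin{theorem}\label{thm:char}
For every connected $\cY\in\Sm_{BG}$, the spectrum $\Map(\cY_+,\MB_G)$ is $\Z$ in degree zero, generated by the unit. Conversely, if $E\in\SH(BG)$ is effective and a map $\one\to E$ has this property, then it extends uniquely to an equivalence $\MB_G\to E$.
\end{theorem}
\begin{proof}
For the first claim write $\cY=[Y/\GL_n]$, so that $Y$ is connected. By Proposition \ref{prop:basic} we may work over $B\GL_n$. There the cofiber of a dense open immersion lies in $\SH^{>0}$, as one sees by stratifying the complement. The variety $Y=[(Y\times\GL_n)/\GL_n]$ is a dense open in the vector bundle $[(Y\times\A^{n^2})/\GL_n]$ over $\cY$. So the mapping spectrum is the motivic cohomology of $Y$ in weight zero, which is $\Z$.

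Now let $E$ be as in the statement. If $N$ is a vector bundle of positive rank on $\cY$, then $N-0\to\cY$ is bijective on connected components. Hence $E$ is right orthogonal to $\SH(BG)^{>0}$, and the unit extends uniquely over $\MB_G$. The extension is a map of effective spectra which induces an equivalence on every $\Map(\cY_+,-)$, so it is an equivalence.
\end{proof}

\subsection{The case of a gerbe}

\begin{proposition}\label{prop:gerbe}
For every gerbe $f:\cG\to\spec(F)$ the map $\MZ_F\to f_*\MB_\cG$ is an equivalence.
\end{proposition}
\begin{proof}
Both sides are effective, the target by Theorem \ref{thm:eff}. It therefore suffices to compare maps out of $U_+$ for connected smooth $F$-varieties $U$. The stack $\cG\times U$ is connected, so by Theorem \ref{thm:char} the induced map is a ring map $\Z\to\Z$.
\end{proof}

\begin{example}
Let $G=\G_m$ and let $L$ be its standard character. Since $[(L-0)/G]$ is a point, the Gysin sequence and Proposition \ref{prop:gerbe} give a cofiber sequence $\MZ\to f_*\MB_G\tw{L}\to\MZ\tw{1}$. It splits because motivic cohomology vanishes in negative weights. The second summand is the class in degree two mentioned in the introduction.
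\end{example}

\section{Quotient Theorem}\label{sec:quot}

In this section we pass from gerbes to arbitrary good quotients. The group $G$ is reductive, except in Theorem \ref{thm:adj}. For a $G$-variety $X$ with a good quotient, write $\pi_X:[X/G]\to X\git G$ for the projection.

\subsection{Contraction to closed orbits}
Fix $E\in\SH(BG)$, and write $E$ also for its pullbacks. Let $X$ be affine and $Z\subseteq X$ closed and invariant. Then $i:Z\git G\to X\git G$ is a closed immersion, and there is a restriction map
\begin{equation}\label{eqn:res}
i^*\pi_{X*}E\to\pi_{Z*}E.
\end{equation}
The next lemma is a form of the contraction principle for $\G_m$-actions, see e.g.\ \cite{DG}.

\begin{lemma}\label{lem:cone}
The map (\ref{eqn:res}) is an equivalence if $X$ is a $G$-vector bundle over $Z$ and $Z$ is its zero section.
\end{lemma}
\begin{proof}
Put $C=X\git G$ and let $r:C\to Z\git G$ be the projection. Scalar multiplication descends to a map $a:\A^1\times C\to C$ over $Z\git G$. It satisfies $a_1=\id$, $a_0=ir$ and $a\circ(\id\times i)=i\circ\pr$. Let $A=\pi_{X*}E$. Since $E$ is pulled back from $BG$, scalar multiplication and smooth base change give a map
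$$
\phi:a^*A\to(\id\times\pi_X)_*E\wkeq\pr^*A,
$$
which is the identity over $1\in\A^1$.

Let $A'$ be the fiber of $A\to i_*i^*A$. Then $a^*A'$ vanishes on $\A^1\times Z\git G$, so $\Map(a^*A',\pr^*i_*i^*A)\wkeq 0$. Hence $\phi$ induces a unique map $\phi':a^*A'\to\pr^*A'$. By the same uniqueness $\phi'$ is the identity over $1$. Consider the endomorphism
$$
r_*A'\to(r\,\pr)_*a^*A'\xrightarrow{\phi'}(r\,\pr)_*\pr^*A'\wkeq r_*A'.
$$
The last equivalence is given by restriction to any rational point of $\A^1$. Restricting to $1$ shows that the endomorphism is the identity. Restricting to $0$ shows that it factors through $r_*r^*i^*A'\wkeq0$. So $r_*A'\wkeq0$, that is, $r_*A\wkeq i^*A$. Finally, the composite $r_*A\to i^*A\to\pi_{Z*}E$ is restriction to the zero section, which is an equivalence by homotopy invariance.
\end{proof}

\begin{proposition}\label{prop:contract}
The map (\ref{eqn:res}) is an equivalence whenever $X$ and $Z$ are smooth.
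\end{proposition}
\begin{proof}
We first construct an affine $G$-variety $X'\supseteq Z$ with equivariant \'etale maps to $X$ and to the normal bundle $\nu$ of $Z$ in $X$, both the identity on $Z$.

Embed $Z$ in a representation $W$, with normal bundle $\nu_W$. By linear reductivity the embedding extends to an equivariant map $X\to W$, and the surjection $Z\times W\to\nu_W$ splits equivariantly. The splitting gives a map $\nu_W\to W$, $(z,v)\mapsto z+v$, which is \'etale along $Z$. Then $X'=X\times_W\nu_W$ contains $Z$, retracts onto $Z$, and is \'etale over $X$ along $Z$. Let $I$ be the ideal of $Z$ in $X'$. An equivariant $\mathcal O(Z)$-linear splitting of $I\to I/I^2$ defines a map $X'\to\nu$, also \'etale along $Z$. Disjoint closed invariant subsets are separated by invariant functions. After inverting one, both maps are \'etale everywhere.

Now recall Luna's fundamental lemma \cite[II.2]{Lun}. Suppose that, over an algebraically closed field, an equivariant \'etale map $X'\to X$ of smooth affine varieties sends a closed orbit $O$ injectively to a closed orbit. Then on a neighborhood of the image of $O$ in $X'\git G$, the map $X'\git G\to X\git G$ is \'etale and $X'$ is the pullback of $X$. This applies to every closed orbit of $Z$ over $\bar k$. The largest open set on which the conclusion holds is Galois invariant, so it is a neighborhood of $Z\git G$ defined over $k$.

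By smooth base change, the maps (\ref{eqn:res}) for $(X,Z)$ and for $(X',Z)$ are therefore equivalent. The same holds for $(X',Z)$ and $(\nu,Z)$. We conclude by Lemma \ref{lem:cone}.
\end{proof}

For $y\in X\git G$, the fiber of $\pi_X$ over $y$ has a unique closed point. With its reduced structure this point is a gerbe $f_y:\cG_y\to\spec(k(y))$.

\begin{corollary}\label{cor:stalk}
Let $X$ be a smooth $G$-variety with a good quotient and let $y\in X\git G$. Then $\cG_y$ is the generic fiber of $\pi_Z$ for a smooth invariant subvariety $Z\subseteq X$, and the restriction map $y^*\pi_{X*}E\to f_{y*}E$ is an equivalence.
\end{corollary}
\begin{proof}
Let $[Z/G]$ be the reduced closure of $\cG_y$. Then $Z\git G$ is the reduced closure of $y$, and $\cG_y$ is the generic fiber of $\pi_Z$. The singular locus of $Z$ is closed and invariant and misses $\cG_y$, so its image in $X\git G$ is closed and misses $y$. After replacing $X\git G$ by an affine neighborhood of $y$, the pair $(X,Z)$ is smooth and affine. Apply Proposition \ref{prop:contract} and pass to the generic fiber.
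\end{proof}

\subsection{Proof of the Quotient Theorem}

\begin{theorem}\label{thm:quot}
Let $X$ be a smooth $G$-variety with a good quotient. Then
$$
\MZ_{X\git G}\to\pi_{X*}\MB_{[X/G]}
$$
is an equivalence in $\SH(X\git G)$.
\end{theorem}
\begin{proof}
The pullbacks to the points of a variety are jointly conservative \cite[Proposition B.3]{BH}. Apply Corollary \ref{cor:stalk} with $E=\MB_G$. By Proposition \ref{prop:basic}(1) the pullbacks of $E$ to $[X/G]$ and to $\cG_y$ are $\MB_{[X/G]}$ and $\MB_{\cG_y}$. So at $y$ our map becomes $\MZ_{k(y)}\to f_{y*}\MB_{\cG_y}$, which is an equivalence by Proposition \ref{prop:gerbe}.
\end{proof}

For $f:BG\to\spec(k)$ we obtain an equivalence in $\DM(k)$,
\begin{equation}\label{eqn:h}
f_*\iHom(X_+,\MB_G)\wkeq h(X\git G).
\end{equation}
Put $M_G(X)=\MB_G\otimes X_+$. The inflation functor $\DM(k)\to\DM_G(k)$ is $f^*$ followed by extension of scalars along $\MZ_{BG}\to\MB_G$, and its right adjoint is $f_*$.

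\begin{theorem}\label{thm:adj}
For any linear algebraic group $G$, inflation is fully faithful and has a left adjoint $f_\natural$. If $G$ is reductive and $X$ is a smooth $G$-variety with a good quotient, then $f_\natural M_G(X)\wkeq M(X\git G)$, naturally in $X$.
\end{theorem}
\begin{proof}
The category $\DM(k)$ is generated by dualizable objects and $f_*$ preserves colimits, so $f_*$ satisfies the projection formula. Full faithfulness then follows from Proposition \ref{prop:gerbe}.

Let $q:\cZ\to BG$ be in $\Sm_{BG}$, with $\cZ$ a reductive gerbe over $B$. Theorem \ref{thm:quot} for $\GL_n$ gives $f_*(\MB_G\otimes q_*\one)\wkeq h(B)$. By Corollary \ref{cor:gen}(2) the functor $f_*:\DM_G(k)\to\DM(k)$ thus preserves compact objects. For compact $P\in\DM_G(k)$ and $A\in\DM(k)$, maps from $P$ to the inflation of $A$ are computed by
$$
\Map(\MZ,f_*(P^\vee)\otimes A)\wkeq\Map\big((f_*P^\vee)^\vee,A\big).
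$$
So the left adjoint exists on compact objects, where $f_\natural P=(f_*P^\vee)^\vee$, and hence on all objects. The last claim is the dual of (\ref{eqn:h}).
\end{proof}

\subsection{Transfers}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The object $P=M_G(G/H)$ is dualizable by Lemma \ref{lem:cpt}. Coevaluation, the diagonal of $G/H$ and evaluation define the Becker-Gottlieb transfer
$$
\tau:\MB_G\to P\otimes P^\vee\to P\otimes P\otimes P^\vee\to P.
$$
Its composite with the projection $P\to\MB_G$ is the trace of $\id_P$. By Theorem \ref{thm:char} the endomorphism ring of the unit of $\DM_G(k)$ is $\Z$, so this trace is an integer which may be computed after restriction to the trivial group. There it is the trace of the identity of $M(G/H)$, which is $\chi(G/H)$ by realization.

The $G$-variety $X\times G/H$ has the good quotient $X\git H$. Tensoring $\tau$ with $M_G(X)$ and applying $f_\natural$ gives the required map, by Theorem \ref{thm:adj}. Finally $N$ is reductive, and $\chi(G/N)=1$ by the classical theorem of Hopf and Samelson.
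\end{proof}

\section{Equivariant cycles}\label{sec:cycles}

In this section $G$ is finite, and we compare $\MB_G$ with the construction of \cite{HVO,HVO2}. From \cite{HVO} we use only the description of the points of the equivariant Nisnevich topology (\S3) and the compatibility of transfers with sheafification (\S4).

Let $X$ be a smooth $G$-variety over $F$ and $\cX=[X/G]$. Consider the category whose objects are those of $\Sm_\cX$ and whose morphisms are the invariant finite correspondences over $X$. Let $D^{\eff}(\cX)$ be the Nisnevich and $\A^1$-localization of the derived category of additive presheaves on it. Since sheafification preserves transfers, this localization is computed on underlying presheaves. Write $\Z(\cY)$ for the object represented by $\cY$. Inverting $T^\rho$ gives $\Sigma^\infty:D^{\eff}(\cX)\to D(\cX)$. For the trivial group these are Voevodsky's categories.

There is an adjunction $\gamma^*:\SH(\cX)\rightleftarrows D(\cX):\gamma_*$. The functor $\gamma_*$ is conservative and preserves colimits. It commutes with direct images, smooth pullbacks and passage to generic fibers. Put $\MB^{tr}=\gamma_*\Z$. Over $BG$ this is the spectrum with spaces $\Z_{tr,G}(T^{n\rho})$. For dualizable $E$ the projection formula gives
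\begin{equation}\label{eqn:proj}
\MB^{tr}\otimes E\wkeq\gamma_*\gamma^*E.
\end{equation}

Let $f:\cG\to\spec(F)$ be a gerbe of the form $[\spec(L)/G]$, with $L$ a finite \'etale $F$-algebra. Write $f_*^{\eff}:D^{\eff}(\cG)\to D^{\eff}(F)$ for the right adjoint of pullback. It preserves colimits.

\begin{lemma}\label{lem:naive}
\begin{enumerate}
\item For $\cY\in\Sm_\cG$, the object $\Z(\cY)$ lies in the thick subcategory generated by the $\Z(\cZ)$, where $\cZ\in\Sm_\cG$ is a gerbe admitting a map to $\cY$.
\item If $\cZ=[Z/G]\in\Sm_\cG$ is a gerbe over $B$, then the transposed graph of the finite \'etale map $Z\to B$ induces an equivalence $\Z(B)\to f_*^{\eff}\Z(\cZ)$.
\item We have $(f_*^{\eff}M)\tw{m}\wkeq f_*^{\eff}(M\tw{m})$ for all $M$ and $m\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (1) by induction on the largest order of a stabilizer. By stratification and purity it suffices to treat the Thom space of a vector bundle $\pi^*\nu_0\oplus\nu'$ on a gerbe $\pi:\cZ\to B$, with $\nu'$ moving. This Thom space is the total cofiber of the square formed by $\cZ$, $\pi^*\nu_0-0$, $\nu'-0$, and the fiber product of the last two over $\cZ$. The first two stacks are gerbes and the other two have smaller stabilizers.

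For (2), consider the functor $M\mapsto M(\cG\times-)$ on complexes of presheaves. It preserves local objects and commutes with the $\A^1$-singular complex. If $S$ is Henselian local then $\spec(L)\times S$ is semilocal Henselian with a single closed orbit, so the functor also preserves Nisnevich local equivalences. It therefore computes $f_*^{\eff}$ on any complex. Its value on $\Z(\cZ)$ sends $U$ to the group of invariant finite correspondences from $U$ to $Z$. Since $G$ is transitive on the geometric fibers of $Z\to B$, these are exactly the pullbacks of finite correspondences from $U$ to $B$.

By (1) and (2), the map $f_*^{\eff}M\otimes A\to f_*^{\eff}(M\otimes f^*A)$ is an equivalence on generators, where it reads $\Z(B)\otimes\Z(U)\wkeq\Z(B\times U)$. This gives (3).
\end{proof}

\begin{proposition}\label{prop:tr}
If $\pi:\cZ\to B$ is a gerbe in $\Sm_{BG}$, then $\Z\to\pi_*\Z$ is an equivalence in $D(B)$. Equivalently, $\MZ_B\wkeq\pi_*\MB^{tr}$.
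\end{proposition}
\begin{proof}
We use induction on the order of the stabilizer, for all base fields at once. By Corollary \ref{cor:stalk} applied to $\MB^{tr}$, it suffices to treat a gerbe $f:\cG\to\spec(F)$ as above. Consider the natural map
$$
\theta_M:\Sigma^\infty f_*^{\eff}M\to f_*\Sigma^\infty M,\qquad M\in D^{\eff}(\cG).
$$
Both sides preserve colimits. Since $f_*^{\eff}\Z\wkeq\Z$, we must show that $\theta_\Z$ is an equivalence.

On $\cG$ write $\rho=\mathcal O^a\oplus V$ with $V$ moving. Every moving bundle embeds in a multiple of $V$, so we may form $\Et=\colim_n\Z\tw{nV}$ in $D^{\eff}(\cG)$. The proof of Lemma \ref{lem:phi}(1) applies to it unchanged. The fiber of $\Z\to\Et$ is $\colim_n\Z(nV-0)$. By Lemma \ref{lem:naive}(1) it is enough to treat $M=\Et$, and $M=\Z(\cZ)$ for gerbes $\cZ$ with smaller stabilizer.

Let $M$ be an $\Et$-module. The map $\Z\to\Z\tw{V}$ becomes an equivalence after tensoring with $\Et$, so suspension by $T^V$ and its right adjoint are the identity on $\Et$-modules. Hence
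$$
\Omega^\infty\Sigma^\infty M\wkeq\colim_n\iHom(\Z\tw{n\rho},M\tw{n\rho})\wkeq\colim_n\iHom(\Z\tw{na},M\tw{na}).
$$
By Lemma \ref{lem:naive}(3) and Voevodsky's Cancellation Theorem \cite{V:can}, the functor $f_*^{\eff}$ sends $M\to\Omega^\infty\Sigma^\infty M$ to an equivalence. This says that $\Omega^\infty\theta_M$ is an equivalence. Applying it to $M=\Et\tw{m}$ for all $m\geq0$ shows that $\theta_{\Et}$ is an equivalence.

Now let $\pi:\cZ\to B$ be a gerbe in $\Sm_\cG$ with smaller stabilizer. Factor $\pi$ as
$$
\cZ\xrightarrow{q}\cG\times B\xrightarrow{g}B,
$$
where $q$ is finite \'etale. Write $b$ for $B\to\spec(F)$ and for its base change to $\cG$. On categories of correspondences $q_\#$ is right adjoint to $q^*$, with unit the transposed graph $t$. Hence $C=q_\#\Z$ is also $q_*\Z$ in $D(\cG\times B)$. The equivalence of Lemma \ref{lem:naive}(2) is adjoint to $b_\#t$, so it identifies $\theta_{\Z(\cZ)}$ with the composite
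$$
b_\#\Z\to b_\#g_*C\xrightarrow{\chi}f_*b_\#C.
$$
Here $\chi$ is the exchange map. The first map is $b_\#$ applied to $\Z\to\pi_*\Z$, which is an equivalence by induction.

To treat $\chi$, consider the commutative square of exchange maps
$$
\xymatrix{
b_\#g_*\gamma_*C\ar[r]\ar[d] & f_*b_\#\gamma_*C\ar[d]\\
\gamma_*b_\#g_*C\ar[r]^{\gamma_*\chi} & \gamma_*f_*b_\#C.
}
$$
Gepner-Heller prove that for a finite group the fixed point functor commutes with $b_\#$, for any smooth map $b$ of schemes with trivial action \cite[\S6]{GH}. Direct image along the finite \'etale map $\cG\to BG$ also commutes with $b_\#$, since it agrees with the left adjoint of pullback. So the top arrow is an equivalence. We have $g_*C\wkeq\Z$, and $\gamma_*C\wkeq\MB^{tr}\otimes q_\#\one$ by (\ref{eqn:proj}). The left arrow is therefore the map (\ref{eqn:proj}) for $B_+$, and the right arrow is $f_*$ of that map for $\cZ_+$. Both objects are dualizable by Lemma \ref{lem:cpt}. Hence $\gamma_*\chi$ is an equivalence, and so is $\chi$.
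\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The unit $\Z$ of $D^{\eff}(BG)$ is the presheaf $\cY\mapsto\Z^{\pi_0\cY}$, which is homotopy invariant and satisfies Nisnevich excision. By Proposition \ref{prop:tr} the map $\Z\to\Omega^\infty\Sigma^\infty\Z$ is an equivalence on sections over gerbes. By Lemma \ref{lem:naive}(1) it is an equivalence. So $\Map(\cY_+,\MB^{tr})=\Z$ for connected $\cY$, and as in Theorem \ref{thm:char} the unit extends to a map $c:\MB_G\to\MB^{tr}$.

Let $\pi:\cZ\to B$ be a gerbe in $\Sm_{BG}$. By Theorem \ref{thm:quot} and Proposition \ref{prop:tr}, $\pi_*c$ is an endomorphism of $\MZ_B=s_0(\one)$ compatible with the unit, so it is the identity. Since the $\cZ_+\tw{m}$ generate $\SH(BG)$ by Corollary \ref{cor:gen}, $c$ is an equivalence. It respects the ring structures, because $s_0(\one)$ has a unique one with the given unit.

For the second claim we argue as in \cite{RO}. By Corollary \ref{cor:gen} the category $\SH(BG)$ is generated by dualizable objects, so (\ref{eqn:proj}) holds for all $E$. As $\gamma_*$ is conservative and preserves colimits, it identifies $D(BG)$ with the category of $\MB^{tr}$-modules.
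\end{proof}

\section{Topological comparison}\label{sec:top}

In this last section $k=\C$, the group $G$ is reductive, and $K\subseteq G(\C)$ is a maximal compact subgroup. We refer to \cite{May} for genuine $K$-spectra.

For a closed subgroup $L\subseteq K$ with Zariski closure $L_\C$ we have $X(\C)^L=X^{L_\C}(\C)$, and $L_\C$ is reductive with maximal compact subgroup $L$. Passing to $L_\C$-fixed points preserves Nisnevich squares and vector bundle torsors, and complex points send Nisnevich squares to homotopy pushouts \cite{DI}. By the universal property, $X\mapsto X(\C)$ extends to a symmetric monoidal, colimit preserving functor $\RRe$ from $\SH(BG)$ to genuine $K$-spectra. It commutes with inflation and with restriction to the subgroups $L$.

Let $f:BG\to\spec(\C)$. By adjunction we get a natural map $\alpha_E:\RRe(f_*E)\to(\RRe E)^K$. The realization of $\Et$ is the $K$-space whose $K$-fixed points are $S^0$ and whose other fixed point sets are contractible. On an $\Et$-module $\Et\otimes f^*A$, both sides of $\alpha$ are thus $\RRe A$, by Lemma \ref{lem:phi}. So $\alpha$ computes geometric fixed points:
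\begin{equation}\label{eqn:geom}
\RRe f_*(\Et\otimes E)\wkeq\Phi^K\RRe E.
\end{equation}

\begin{theorem}\label{thm:betti}
There is an equivalence $\RRe\MB_G\wkeq\HB$. The map $\alpha_{\MB_G\otimes E}$ is an equivalence for every $E\in\SH(BG)$.
\end{theorem}
\begin{proof}
Put $R=\RRe\MB_G$. We first show that $R$ is connective. By Proposition \ref{prop:cells} and Theorem \ref{thm:quot}, the spectrum $f_*\MB_G\tw{V_n}$ is an extension of objects $h(B)\tw{m}$ with $B$ smooth and $m\geq\dim B$. Since $\RRe\MZ\wkeq H\Z$ \cite{Lev:comp}, such an object realizes to $\Sigma^{2m}\Map(B(\C)_+,H\Z)$, which is connective. By (\ref{eqn:geom}), $\Phi^KR$ is connective. By Proposition \ref{prop:basic} the same holds for every $\Phi^LR$, and a $K$-spectrum with connective geometric fixed points is connective.

The ring map $\MZ_{BG}\to\MB_G$ realizes to an equivalence of underlying spectra. So the Borel completion of $R$ is that of $H\Z$ with trivial action. The $L$-fixed points of the latter have homotopy groups $H^{-*}(BL,\Z)$, so its connective cover is $\HB$. Since $R$ is connective we obtain a ring map $\psi:R\to\HB$, compatible with restriction to subgroups.

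We claim that the composite
$$
\beta_E:\RRe f_*(\MB_G\otimes E)\xrightarrow{\alpha}(R\otimes\RRe E)^K\xrightarrow{\psi}(\HB\otimes\RRe E)^K
$$
is an equivalence for all $E$. For $E=\one$ it is a unital self-map of $H\Z$. Hence the claim holds when $E$ is the dual of $B_+$, for a smooth variety $B$ with trivial action.

By Corollary \ref{cor:gen} it remains to treat the dual of $Z_+$, where $[Z/G]\to B$ is a reductive gerbe. Then $Z$ is affine by Serre's criterion, and $B=Z\git G$. The projection $Z\to B$ induces an equivalence on the sources of $\beta$, by (\ref{eqn:h}). The targets are the singular cochains of $B(\C)$ and of the orbit space $Z(\C)/K$ \cite{LMM}. The map $Z(\C)/K\to(Z\git G)(\C)$ is a homotopy equivalence for every affine $G$-variety $Z$ \cite{Nee,Sch}. This proves the claim.

Taking $E=\Et$ and using (\ref{eqn:geom}), we find that $\Phi^K\psi$ is an equivalence. The same holds for all closed subgroups, so $\psi$ is an equivalence. The claim then gives the assertion about $\alpha$.
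\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The first assertion is Theorem \ref{thm:betti}. For $A\in\SH(\C)$ let $\Delta(A)$ be the fiber of $\Map(\one,A)/\ell\to(\RRe A)/\ell$. Let $\mathcal B_n$ be the class of those $A$ with $\pi_i\Delta(A)=0$ for $i\geq n-1$. It is closed under extensions and finite limits, and it grows with $n$.

The Beilinson-Lichtenbaum theorem \cite{SV,V:BK} states that for smooth $Q$ and $m\geq 0$ the map $H^p_{\mathcal M}(Q,\Z/\ell(m))\to H^p(Q(\C),\Z/\ell)$ is bijective for $p\leq m$ and injective for $p=m+1$. In other words $h(Q)\tw{m}\in\mathcal B_m$. By resolution of singularities, cdh descent and induction on the dimension, this holds for every variety $Q$.

We may replace $X$ by an affine vector bundle torsor over it. By Proposition \ref{prop:cells}, $\one\tw{V}$ is an extension of cells $\iHom(Z_+,\one)\tw{m}$ with $Z$ affine and $0\leq m\leq|V|$. By (\ref{eqn:h}) the spectrum
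$$
A=f_*\iHom(X_+,\MB_G\tw{V})
$$
is then an extension of the objects $h((X\times Z)\git G)\tw{m}$. Hence $A\in\mathcal B_{|V|}$. Since $X_+$ is dualizable, Theorem \ref{thm:betti} identifies the map of the theorem with $\pi_{2|V|-p}$ of $\Map(\one,A)/\ell\to(\RRe A)/\ell$. This is bijective for $p\leq|V|$ and injective for $p=|V|+1$.
\end{proof}

\end{document}
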